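\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thrm}{Theorem}
\newtheorem{coro}[thrm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\IA}{\mathrm{IA}}
\newcommand{\IO}{\mathrm{IO}}
\newcommand{\Aut}{\mathrm{Aut}\,}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Nov}{\mathrm{Nov}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sL}{\mathsf{L}}

\begin{document}
\title[Finiteness properties of the Johnson filtration]
{All terms of the Johnson filtration are finitely presentable in large rank}
\author{Claude}
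\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for $n\ge 3k+2$, a subgroup of the IA-automorphism group of a free group of rank $n$, or of the Torelli group of genus $n$, is of type $F_k$ as soon as it contains a term of the lower central series. In particular, for $n\ge 8$ all terms of the two Johnson filtrations, among them the Johnson kernel, are finitely presentable.
\end{abstract}
\maketitle

\section{Introduction}

Let $F_n$ be a free group with abelianization $H=\Z^n$, and write $\gamma_c$ for the $c$-th term of a lower central series. The automorphisms of $F_n$ which act trivially on $F_n/\gamma_{c+1}F_n$ form the $c$-th term $\mathcal A_n(c)$ of the Johnson filtration. The first term is the IA-automorphism group $\IA_n$, whose image in $\mathrm{Out}\,F_n$ we denote by $\IO_n$. The mapping class group of a surface of genus $n$ with one or no boundary component is filtered in the same way. Its first term is the Torelli group $\cI_{n,1}$ or $\cI_n$, and its second term is the Johnson kernel.

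A basic problem is to decide which finiteness properties these normal subgroups inherit. Recall that a group is of type $F_k$ if it has a classifying space with finite $k$-skeleton. Thus $F_1$ means finitely generated and $F_2$ means finitely presentable. Magnus \cite{Mag} and Johnson \cite{J2} proved finite generation of $\IA_n$ and, for $n\ge3$, of the Torelli groups. Ershov and He \cite{EH} and Church, Ershov and Putman \cite{CEP} extended this to the $c$-th terms, when $n$ exceeds a linear function of $c$.

Beyond finite generation, Krsti\'c and McCool \cite{KM} proved that $\IA_3$ has no finite presentation. Recently Ershov \cite{Er} obtained finite presentability of some groups lying between $\IA_n$ and $\Aut F_n$, and Gaifullin \cite{G1} proved that $H_k(\cI_n;\Z)$ is finitely generated for $k\le n-2$. Finite presentability is recorded as open in \cite{Er,G2} already for the first terms.

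Further down, even finite generation fails. Satoh \cite{Sat} proved this for the kernel $\cK_n$ of the Magnus representation $r_M:\IA_n\to\mathrm{GL}(n,\Z[H])$, and Church and Farb \cite{CF} for its analogue in the Torelli group. Let $\cK_n(c)$ be the kernel of $r_M$ modulo the $c$-th power of the augmentation ideal. Then $\cK_n(c)\supset\gamma_c\IA_n$ and $\cK_n=\bigcap_c\cK_n(c)$. We show that in large rank no finiteness is lost at any finite depth.

\begin{thrm}[$=$ Theorem \ref{T-main}]\label{T-1}
Let $k\ge1$ and $n\ge 3k+2$, and let $N$ be one of $\IA_n$, $\IO_n$, $\cI_{n,1}$, $\cI_n$. Every subgroup of $N$ which contains $\gamma_cN$ for some $c$ is of type $F_k$.
\end{thrm}

The bound does not depend on $c$. We do not claim that it is optimal.

\begin{coro}
For $n\ge8$ and all $c\ge1$, the groups $\mathcal A_n(c)$, $\gamma_c\IA_n$ and $\cK_n(c)$ are finitely presentable. So are the Johnson kernel and all other terms of the Johnson filtration and of the lower central series of $\cI_{n,1}$ and $\cI_n$. For $n\ge3k+2$, each of these groups has finitely generated integral homology in degrees at most $k$.
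\end{coro}

We first treat $N$ itself, starting from Gaifullin's idea \cite{G1}: control one transvection by means of a complex of homologous curves, and then use bounded generation. In passing from homology to relations, the difficulty is that the arithmetic quotient does not act on the relations of $N$. It acts only on the germ, at one point, of a compact space of sets of relations. We prove that this point is isolated, using the centrality of $K_2$ over an infinite product of copies of $\Z$. We then descend the lower central series with Bieri--Neumann--Strebel--Renz invariants. The use of commuting subgroups and Zariski density at this stage comes from \cite{EH,CEP}, and a distortion argument removes the dependence on $c$.

Section \ref{S-Pre} collects the tools. In Section \ref{S-Y} we prove that the complexes of homologous spheres and curves are highly connected. In Section \ref{S-Tr} we study the extension of $N$ by one transvection. Section \ref{S-N} deals with $N$, and Section \ref{S-J} with its subgroups.

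\tableofcontents

\section{Preliminaries}\label{S-Pre}

\subsection{Notation and conventions}

We treat two cases together.
\begin{itemize}
\item In the \emph{free case}, $M_{r,b}$ is the connected sum of $r$ copies of $S^1\times S^2$ with $b$ open balls removed, and a \emph{wall} is an embedded sphere. We put $N_n=\IA_n$, $\bar N_n=\IO_n$, $Q=\mathrm{SL}(n,\Z)$, and let $\Gamma$ be the preimage of $Q$ in $\mathrm{Out}\,F_n$.
\item In the \emph{surface case}, $M_{r,b}$ is the compact oriented surface of genus $r$ with $b$ boundary components, and a \emph{wall} is an embedded circle. We put $N_n=\cI_{n,1}$, $\bar N_n=\cI_n$, $Q=\mathrm{Sp}(2n,\Z)$, and let $\Gamma$ be the mapping class group of $M_{n,0}$.
\end{itemize}
We call $r$ the \emph{rank} of $M_{r,b}$. Walls are taken up to isotopy, and a \emph{system} is a set of disjoint, distinct, essential walls. We use the usual dictionary between sphere systems and free splittings \cite{Hat}, and take mapping classes of $3$-manifolds modulo sphere twists.

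We have $\Gamma/\bar N_n=Q$. The groups $\Gamma$, $Q$ and the kernel of $N_n\to\bar N_n$ are of type $F_\infty$. Hence a subgroup of $\bar N_n$ is of type $F_k$ if and only if its preimage in $N_n$ is. For $k\ge2$, type $F_k$ is equivalent to $F_2$ together with $FP_k$.

\subsection{Connectivity}

For a complex or poset $X$, let $d(X)$ be the supremum of the integers $d$ such that $X$ is $(d-2)$-connected. Thus $d(\emptyset)=0$ and $d(X*X')\ge d(X)+d(X')$. Call $X\to X'$ an \emph{$m$-attachment} if, up to homotopy, $X'$ arises from $X$ by attaching cells of dimension $\ge m$. Such a map is bijective on $\pi_i$ for $i\le\lceil m\rceil-2$, and $d(X')\ge\min\{d(X),m+1\}$. Coning off a subcomplex with $d\ge m$ is an $m$-attachment. We use Quillen's fiber lemma (cf.\ \cite[\S9]{Qu}) in the following form.
\begin{itemize}
\item[(Q)] A map of posets $g:X\to X'$, with $X'$ of finite height, is an $m$-attachment if $d(g^{-1}(X'_{\le y}))+d(X'_{>y})\ge m$ for all $y\in X'$.
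\end{itemize}
This follows by adding the elements of $X'$ to the mapping cylinder in decreasing order.

Let $P=M_{r,b}$. We need three facts.

(W1) The complex $\NS(P)$ of systems with connected complement has $d\ge r$ \cite{Har,Hat}. In the free case, the complex of all systems without boundary parallel walls is contractible for $r\ge1$ \cite{Hat}.

(W2) Fix a boundary component of $P$. The complex $W(P)$ of tethered handles has $d\ge r/2$. In the surface case, this is the complex of tethered chains, which is $(r-3)/2$-connected \cite[\S6]{HV}. In the free case, a simplex is a simplex $\sigma$ of $\NS(P)$ together with, for each $S\in\sigma$, the class of a loop at the chosen boundary which crosses $S$ once and misses the rest of $\sigma$. This is a join complex over $\NS(P)$, which is weakly Cohen--Macaulay of dimension $r-1$, and the projected link of a $p$-simplex is the complex $\NS$ of a manifold of rank $r-p-1$. So \cite[Theorem 3.6]{HW} gives the same bound. In both cases, a neighborhood of the chosen boundary component and a $p$-simplex $\tau$ is a submanifold $R_\tau\cong M_{p+1,2}$.

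(W3) Let $P'$ be obtained from $P$ by capping a boundary component $p$, and assume that $P'$ has boundary and is not $M_{0,2}$. Let $\sigma$ be a system in $P'$, possibly with boundary parallel walls. The systems in $P$ which map bijectively onto $\sigma$ are the vertices of the tree dual to the preimage of $\sigma$ in the universal cover of $P'$. The edges correspond to the systems in which one wall is doubled, with $p$ between the two copies. This is a consequence of the Birman exact sequence; compare \cite{KLS}.

\subsection{$\Sigma$-invariants}

For a character $\chi\neq0$ from a group $G$ to $\mathbf R$, let $\Nov_\chi$ be the Novikov completion of $\Z[G]$ in the direction $\chi\to+\infty$. If $\chi(g)\ne0$, then $g-1$ is a unit in $\Nov_\chi$. So a subgroup with such a central element has zero homology with coefficients in $\Nov_\chi$. For (S1)--(S3) below see \cite{BR,Re,FGS}.
\begin{itemize}
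\item[(S1)] Let $G$ be of type $F_k$. The set $\Sigma^k(G)$ is open in the sphere of characters. A subgroup $K\supset[G,G]$ is of type $F_k$ if and only if $\Sigma^k(G)$ contains all $\chi$ which vanish on $K$. We have $\chi\in\Sigma^k(G)$ if and only if $H_i(G;\Nov_\chi)=0$ for $i\le k$ and, when $k\ge2$, also $\chi\in\Sigma^2(G)$. If $\chi$ is nonzero on the center, then $\chi\in\Sigma^k(G)$.
\item[(S2)] Let $X$ be the universal cover of a $K(G,1)$ with finite $k$-skeleton, and let $h:X\to\mathbf R$ be continuous with $h(gx)=\chi(g)+h(x)$. If an equivariant cellular self-map of $X$ raises $h$ by at least some $\varepsilon>0$ on the $k$-skeleton, then $\chi\in\Sigma^k(G)$.
\item[(S3)] Let $C$ be a finite free $\Z[G]$-complex and $G/K\cong\Z^r$. The characters of $G/K$ with $H_i(\Nov_\chi\otimes_GC)=0$ for $i\le k$ form an open set. If all nonzero characters do so, then $C$ is equivalent over $\Z[K]$ to a free complex which is finitely generated in degrees $\le k$.
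\item[(S4)] (Meinert \cite{Me}.) Let $G$ act cocompactly on a simply connected $2$-complex. If $\chi$ is nonzero on all cell stabilizers, lies in $\Sigma^1$ of the edge stabilizers and in $\Sigma^2$ of the vertex stabilizers, then $\chi\in\Sigma^2(G)$. If a character of a retract of $G$ pulls back into $\Sigma^2(G)$, then it lies in $\Sigma^2$ of the retract.
\item[(S5)] (Meier--Meinert--VanWyk \cite{MMV}.) A character of a right-angled Artin group with simply connected flag complex lies in $\Sigma^2$ if it is nonzero on all standard generators.
\end{itemize}

Given a character $\chi$ of $G'$, call a subgroup $G\subset G'$ \emph{$\chi$-good} if the inclusion factors through a group on which $\chi$ pulls back to an element of $\Sigma^2$. By (S4), if $G'$ is itself $\chi$-good, then $\chi\in\Sigma^2(G')$.

\begin{lem}\label{L-good}
Let a finitely presented subgroup $G\subset G'$ act without rotations on a simply connected complex $X$. Suppose that the vertex stabilizers are $\chi$-good, that $\chi$ lies in $\Sigma^1$ of the edge stabilizers, and that $\chi$ is nonzero on the stabilizers of $2$-cells. Then $G$ is $\chi$-good.
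\end{lem}
\begin{proof}
The group $G$ is the filtered colimit of the fundamental groups $G_\Delta$ of the induced complexes of groups over the finite connected subcomplexes $\Delta\subset X^{(2)}/G$. So the identity of $G$ factors through some $G_\Delta$. For each vertex $v$ of $\Delta$ choose a factorization $G_v\subset G_v^+\to G'$ with $\chi\in\Sigma^2(G_v^+)$, and amalgamate $G_v^+$ to $G_\Delta$ along $G_v$. The resulting group $G^+$ acts cocompactly on a simply connected $2$-complex, with vertex stabilizers $G_v^+$ and the other stabilizers unchanged. Hence $\chi\in\Sigma^2(G^+)$ by (S4), and $G\to G'$ factors through $G^+$.
\end{proof}

\section{The complex of homologous walls}\label{S-Y}

Fix a primitive class $f\in H^1(M_{n,0};\Z)$. Let $Y$ be the complex of systems of cooriented walls each of which is dual to $f$. The aim of this section is the following.

\begin{thm}\label{T-Y}
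If $n\ge2k+2$, then $Y$ is $(k-1)$-connected.
\end{thm}

In the surface case Minahan \cite{Min} proved that $Y$ is $(n-3)$-acyclic, but we also need the fundamental group. As in \cite{HM,Min}, we use the total weight as a Morse function on a complex of cycles. We begin with the descending links.

\subsection{Cobordisms and regions}

A \emph{cobordism} $P$ is a finite disjoint union of manifolds $M_{r,b}$ whose boundary components are divided into \emph{inputs} and \emph{outputs}, each component having at least one of each. Let $e(P)$ be the sum over the components of
\[ (\text{rank})+(\text{number of inputs})-1. \]
A \emph{region} is the isotopy class of a codimension zero submanifold $R$, cut off by walls, which contains all inputs and no outputs, such that each component of $R$ contains an input and each component of $P-R$ contains an output. Its \emph{width} is the number of walls in its frontier. Regions form a poset of finite height, whose least element $0$ is a collar of the inputs. Both $R$ and $P-R$ are cobordisms, and $e(P)=e(R)+e(P-R)$. The regions below $R$ are those of $R$, and the regions above $R$ are those of $P-R$.

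A \emph{weighting} gives each input weight $1$ or $2$, so that each component has total weight $\ge2$. A region $R$ is \emph{admissible} if each of its components which is not a collar has weight $\ge2$. We then weight $P-R$ by giving an input weight $1$ exactly when it bounds a collar of an input of weight $1$. The admissible regions above $R$ are the admissible regions of $P-R$.

A \emph{gathering wall} is a wall, not parallel to an input, which cuts off from its component a part with no outputs and with weight $\ge2$. We call this part its \emph{inside}. Let $\cG(P)$ be the complex of systems of gathering walls. A simplex determines a nonzero admissible region, the union of $0$ and the insides. We call it a \emph{gathering region}. Its width is at most the number of inputs.

For $M_{r,2}$ with one input and one output, and $r\ge1$, let $\cL(r)$ be the complex of systems of walls which separate the input from the output and are parallel to neither.

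\begin{lem}\label{L-one}
If $P$ has rank $r$ and just one input, then $d(\cG(P))\ge r/2$. Moreover $d(\cL(r))\ge(r-1)/2$.
\end{lem}
\begin{proof}
Here $\cG(P)$ is the poset of nonzero regions of width one. Apply (Q) to the map $\tau\mapsto R_\tau$ on the simplices of $W(P)$. For $R$ of rank $\rho$ the fiber is $W(R)$, with $d\ge\rho/2$, and the upper link is $\cG(P-R)$, with $d\ge(r-\rho)/2$ by induction. For $\cL(r)$ use the $(r-2)$-skeleton of $W(P)$, which has $d\ge\min\{r/2,r-1\}$. The upper links are now $\cL(r-\rho)$.
\end{proof}

\begin{pro}\label{P-gat}
Let $P$ be a weighted cobordism.
\begin{enumerate}
\item $d(\cG(P))\ge e(P)/2$.
\item Let $\cF$ be a set of admissible regions containing $0$. Suppose that with each $R$ it contains the union of $R$ with any gathering region of $P-R$. Then $d(\cF-\{0\})\ge e(P)/2$.
\end{enumerate}
\end{pro}
\begin{proof}
We use induction on the largest rank $r$ of a component.

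First, (1) for ranks $\le r$ implies (2) for ranks $\le r$. Indeed, apply (Q) to the map from the simplices of $\cG(P)$ to $\cF-\{0\}$. The fiber over $R$ is $\cG(R)$, with collar components discarded. The upper link has $d\ge e(P-R)/2$ by induction on the height of $\cF$.

For (1) we may assume that $P$ is connected, since $\cG$ takes disjoint unions to joins. Put $e=e(P)$. We use a second induction on the number of inputs, starting with Lemma \ref{L-one}.

\medskip\noindent
\textbf{Case 1.} There are two inputs, both of weight $1$.

Here $e=r+1$, and $\cG(P)$ is the poset of regions of width one. It is nonempty, so let $r\ge1$. Let $\cC(P)$ be the poset of regions $R$ such that $R$ and $P-R$ are connected. If such an $R$ has width $\ge2$, both sides have rank $<r$. Then by induction $d(\cG(R))\ge e(R)/2$, and $d(\cC(P)_{>R})\ge e(P-R)/2$ by (2). If $R$ has width one, $\cG(R)$ is a cone. So $\cG(P)\to\cC(P)$ is an $e/2$-attachment. In particular $\cC$ satisfies the bound (1) in smaller rank. It remains to show that $\cG(P)\to\cC(P)$ is trivial on $\pi_i$ for $i\le\lceil e/2\rceil-2$.

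For a $j$-simplex $\sigma$ of $\NS(P)$, let $\cC_\sigma\subset\cC(P)$ consist of the regions whose frontier does not cross $\sigma$ and whose two sides stay connected when cut along $\sigma$. Let $P_\sigma$ be obtained by cutting along $\sigma$ and capping the new boundary components. Capping gives a homotopy equivalence $\cC_\sigma\to\cC(P_\sigma)$. To see this, cap one component at a time. As both sides of a region are connected, no frontier wall becomes trivial or parallel to another wall of the same frontier. So by (W3) the preimage of the barycenter of a simplex is a subdivided tree. Hence $d(\cC_\sigma)\ge(r-j)/2$, which is at least $e/2-j$ if $j\ge1$.

For a vertex $S$ we enlarge $\cC_S$. Choose an arc between the two inputs crossing $S$ once, and let $R_S\in\cC(P)$ be a neighborhood of the inputs, the arc and $S$. The cone $\cC(P)_{\ge R_S}$ meets $\cC_S$ in $\cC(P-R_S)$, which capping maps isomorphically onto $\cC(P_S)$. So the union of the order complexes of $\cC_S$ and of this cone is contractible. Call it $X_S$, and put $X_\sigma=|\cC_\sigma|$ for $j\ge1$. These complexes grow when $\sigma$ passes to a face. By (Q), with the simplices ordered by reverse inclusion, the projection of
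\[ X=\bigcup_\sigma\sigma\times X_\sigma\ \subset\ \NS(P)\times|\cC(P)| \]
to $\NS(P)$ is an $e/2$-attachment. Since $d(\NS(P))\ge r\ge e/2$, we get $d(X)\ge e/2$.

Let $X'\subset X$ be the union of the cells $\sigma\times\xi$ with $\xi$ a simplex of $\cG(P)$ disjoint from $\sigma$. The fiber of $X'\to\cG(P)$ over $\xi$ is the join of the complexes $\NS$ of the pieces of $P-\xi$, and has $d\ge r$. Thus a sphere of dimension $\le\lceil e/2\rceil-2$ in $\cG(P)$ lifts to $X'$ up to homotopy. It contracts in $X$, and so in $\cC(P)$.

\medskip\noindent
\textbf{Case 2.} Some input $p$ has weight $1$, and the others have total weight $\ge2$.

Cap $p$ to get $P'$. Let $K\subset\cG(P)$ be spanned by the walls which remain gathering walls in $P'$. By (W3), $K\to\cG(P')$ is a homotopy equivalence. The inside of any other vertex $S$ contains exactly two inputs $p,q$, and its rank $\rho$ is $0$ unless $q$ has weight $1$. Add these vertices in order of increasing $\rho$; two with the same $\rho$ are not adjacent. Let $P^S$ be the outside of $S$, in which the input $S$ has the weight of $q$. The link of $S$ at its stage is the join of $\cG(P^S)$ with the complex of walls inside $S$ separating $S$ from $p$ and $q$. The latter has $d\ge\rho/2$, by Lemma \ref{L-one} with $S$ as the input. So the link has $d\ge(e-1)/2$. For the first vertex $\rho=0$, and its link maps isomorphically onto $\cG(P')$, so adding it makes $K$ contractible. Therefore $d(\cG(P))\ge(e+1)/2$.

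\medskip\noindent
\textbf{Case 3.} There are at least two inputs, all of weight $2$.

Lowering the weight of one input $p$ gives a subcomplex covered by Case 2. The missing vertices $S$ have only the input $p$ inside. Add them in order of increasing inside rank $\rho\ge1$. The link is $\cL(\rho)*\cG(P^S)$, where $S$ has weight $1$. It has $d\ge(e-1)/2$, so the bound $e/2$ is preserved.
\end{proof}

\begin{lem}\label{L-thin}
Let $P$ be connected with $i\ge2$ inputs. The poset of regions of width $<i$ has $d\ge e(P)/2$.
\end{lem}
\begin{proof}
Give all inputs weight $1$. Replacing every component of a region which has just one input by a collar preserves the order, shrinks the region, and does not increase the width. So the poset deformation retracts to its admissible members. Together with $0$ they satisfy the hypothesis of Proposition \ref{P-gat}(2).
\end{proof}

\subsection{Proof of Theorem \ref{T-Y}}

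Consider the sums $\sum h_SS$ dual to $f$, where $h_S>0$ and $S$ runs over a cooriented system. They form a complex of polyhedra. Let $\cB$ be the subcomplex of compact cells, which is a deformation retract.

The complex $\cB$ is contractible. For surfaces this is a theorem of Bestvina, Bux and Margalit \cite{BBM}. In the free case, map each cell, compact or not, to its support in the poset of systems whose classes span a space containing $f$. The fibers in (Q) are affine spaces, so this is an equivalence. This poset is upward closed in the poset of all systems. A system outside it has a complementary piece of positive rank, and so has contractible link by (W1). Hence the poset is equivalent to the contractible sphere complex.

The function $\ell=\sum h_S$ is affine on cells and takes positive integer values at vertices. Let $\cB_m$ be the union of the cells on which $\ell\le m$. Then $\cB_1=Y$. It suffices to show that $\cB_{m-1}\to\cB_m$ is an $(n-1)/2$-attachment for $m\ge2$, since $(n-1)/2>k$.

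Each new cell has a top face, on which $\ell\equiv m$. Such a face has a directed dual graph, say with $V$ vertices, and has dimension $V-1$. As $\ell$ is constant, the piece $P_v$ at a vertex $v$ has the same number $i_v$ of inputs and outputs. Counting edges gives $\sum_ve(P_v)=n-1$. Call $v$ a \emph{bead} if $i_v=1$ and \emph{big} otherwise. There is a big vertex, since otherwise $f$ is divisible by $m$. The \emph{core} of the cell is the face of its top face obtained by merging all adjacent beads. Its \emph{complexity} is the pair (total rank of the beads, number of big vertices), ordered lexicographically.

Passing to a face of the top face collapses subgraphs without directed cycles. If such a subgraph becomes a bead, it is a path of beads. So the complexity does not increase, and it stays the same only if the core does.

Add the new cells in order of complexity. At each stage we add, for various cores $\kappa$, disjoint families of cells containing $\kappa$. Up to homotopy this cones off $\partial\kappa*\mathrm{Lk}(\kappa)$. A cell containing $\kappa$ refines each $P_v$ by a graph without directed cycles. Its normal cone is the product over $v$ of the cones of monotone functions on these graphs, modulo constants. Hence $\mathrm{Lk}(\kappa)$ is a join of complexes $D_v$. For a bead of rank $r$ the condition is that $\ell$ does not increase, and $D_v=\cL(r)$. For a big vertex the condition is that $\ell$ strictly decreases in all directions of the cone.

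To identify $D_v$ for big $v$, consider all refinements of $P_v$ in which every piece has an input and an output. The complex of their projectivized cones contains $D_v$. Taking sublevel sets of the monotone functions triangulates it by chains of regions of $P_v$. In the direction of a region $R$, the derivative of $\ell$ is the width of $R$ minus $i_v$. Both $D_v$ and the poset of regions of width $<i_v$ are deformation retracts of the set where the derivative is negative. So $d(D_v)\ge e(P_v)/2$ by Lemma \ref{L-thin}.

There are at most $V-1$ beads, and for these $d(D_v)\ge(e(P_v)-1)/2$. Therefore
\[ d(\partial\kappa*\mathrm{Lk}(\kappa))\ge V-1+\sum_vd(D_v)\ge(n-1)/2. \]
This proves Theorem \ref{T-Y}. \qed

\section{Extensions by a transvection}\label{S-Tr}

In this section $k\ge1$ and $n\ge2k+2$. In the free case we assume, as part of an induction on $n$, that
\begin{equation}\label{eq-ind}
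\IA_r\text{ is of type }FP_j\text{ whenever }2j+2\le r<n.
\end{equation}

\subsection{Tame complexes}

Let $G=N\rtimes\langle u\rangle$ with $u$ of infinite order, and let $\Lambda=\bigoplus_{j\ge0}\Z[N]u^j\subset\Z[G]$. We work in the derived category of $\Lambda$, and write $D_{\ge c}$ for the complexes without homology below degree $c$. A $\Lambda$-module is \emph{elementary} if it is free of finite rank over $\Z[N]$. For any module or complex $C$ there is an exact sequence
\begin{equation}\label{eq-res}
0\to\Lambda u\otimes_NC\to\Lambda\otimes_NC\to C\to0,\qquad \lambda u\otimes x\mapsto\lambda u\otimes x-\lambda\otimes ux.
\end{equation}
So an elementary module has a finite free resolution of length one. A complex is \emph{tame} if it lies in the smallest triangulated subcategory which contains the elementary modules and is closed under direct sums.

The theory of compactly generated subcategories \cite{Ne} gives two facts. First, a map from a perfect complex to a tame one factors through a complex which is perfect over $\Z[N]$. Second, there are natural triangles $tC\to C\to\sL C$ with $tC$ tame, such that every map from a tame complex to $C$ lifts to $tC$. The functor $\sL$ is exact, commutes with sums and kills tame complexes.

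\begin{lem}\label{L-L}
Suppose that a $\Lambda$-complex $C$ is equivalent over $\Z[N]$ to a nonnegatively graded free complex $C'$ which is finitely generated in degrees $<c$. Then $\sL C\in D_{\ge c}$. Also $\sL$ preserves $D_{\ge c}$.
\end{lem}
\begin{proof}
One constructs $\sL X$ from $X$ by repeatedly coning off all nonzero maps $M[j]\to X$ with $M$ elementary, and taking a telescope. If $X\in D_{\ge c}$, such maps have $j\ge c-1$ by \eqref{eq-res}. This gives the second assertion. For the first, let $u$ act on $C'$ by a semilinear chain map which corresponds up to homotopy to its action on $C$. By \eqref{eq-res}, $C'\simeq C$ over $\Lambda$. The subcomplex $C'_{<c}$ is tame, and the quotient lies in $D_{\ge c}$.
\end{proof}

\subsection{The groups of the pieces in the free case}

Let $E_r=F_r\rtimes\IA_r$ be the group of mapping classes of $M_{r,2}$ which preserve both boundary spheres and act trivially on $H_1(M_{r,2})=\Z^r$. The change in the class of an arc from the input to the output is an epimorphism $\theta:E_r\to\Z^r$. Let $J_r$ be its kernel. Then $E_1=\Z$ and $J_1=1$. For $r\ge2$,
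\[ E_r\cong\{(\alpha,\beta)\in\IA_r\times\IA_r\mid\alpha\beta^{-1}\text{ is inner}\}, \]
and $\theta(\alpha,\beta)$ is the class of the element by which $\alpha\beta^{-1}$ conjugates. So $E_r$ is an extension of $\IO_r$ with kernel $F_r\times F_r$. The group $J_r$ is finitely generated, because $\IO_r$ and the fiber product $F_r\times_{\Z^r}F_r$ are. We view characters of $\Z^r$ as characters of $E_r$, and put $c(r)=\max\{2,\lceil r/2\rceil\}$.

\begin{lem}\label{L-van}
If $\chi:\Z^r\to\mathbf R$ is injective and $r\ge2$, then $H_i(E_r;\Nov_\chi)=0$ for $i<c(r)$.
\end{lem}
\begin{proof}
Let $M$ be any $E_r$-module on which $g-1$ is invertible whenever $\chi(g)\ne0$. As $\chi$ is nonzero on both factors of the normal subgroup $F_r\times F_r$, the homology vanishes for $i\le1$.

We show by induction on $r\ge0$ that $H_i(E_r;M)=0$ for $i<r/2$. The group acts without rotations on $W(M_{r,2})$, and the stabilizer of a $p$-simplex $\tau$ is the copy of $E_{r-p-1}$ supported outside $R_\tau$. By (W2) the equivariant homology maps onto $H_i(E_r;M)$. For $p\ge1$ the terms $H_{i-p}(E_{r-p-1};M)$ of its spectral sequence vanish by induction. So $H_i(E_r;M)$ is generated by the images of the homology of vertex stabilizers. Each of these commutes with an element $g$ supported in $R_\tau$ with $\chi(g)\neq0$. Hence the images are zero.
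\end{proof}

For $a\in\Z^r$ put $G_{r,a}=\{(g,j)\in E_r\times\Z\mid\theta(g)=ja\}=J_r\rtimes\Z$.

\begin{lem}\label{L-piece}
For $1\le r<n$, the trivial module of $G_{r,a}$ satisfies $\sL\Z\in D_{\ge c(r)}$.
\end{lem}
\begin{proof}
For $r=1$ the module $\Z$ is elementary. Let $r\ge2$ and $c=c(r)$. By \eqref{eq-ind}, $\Z$ has a countable free resolution over $\Z[\IA_r]$ which is finitely generated in degrees $\le c-2$. Let $K$ run over the subcomplexes spanned by these degrees and finitely many basis elements of degree $c-1$. The group $E_r$ acts on $\Z[F_r]=\Z[E_r/\IA_r]$ and on its augmentation ideal $I$. Put $C_K=K\otimes(I\to\Z[F_r])$. This is a finite free $\Z[E_r]$-complex.

A basis element of degree $j$ contributes a copy of $H_{*-j}(F_r;\Nov_\chi)$ to the Novikov homology, and this is concentrated in degree $j+1$. Hence $H_i(\Nov_\chi\otimes C_K)=H_i(E_r;\Nov_\chi)$ for $i\le c-2$. For $i=c-1$ the groups on the left form a direct system of surjections, whose limit is the group on the right.

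Let $U$ be the set of directions $\chi$ with $H_i(E_r;\Nov_\chi)=0$ for $i<c$. For $\chi\in U$, the module $H_{c-1}(\Nov_\chi\otimes C_K)$ is the lowest homology of a finite free complex, so it is finitely generated. Hence it vanishes for large $K$. By (S3) the same $K$, and all larger ones, work near $\chi$. Thus $U$ is open. It is invariant under $\mathrm{GL}(r,\Z)$, all of whose orbits on the sphere are dense, and it is nonempty by Lemma \ref{L-van}. So $U$ is the whole sphere, and by compactness all large $K$ work for all $\chi$.

By (S3) and Lemma \ref{L-L}, $\sL C_K\in D_{\ge c}$ for large $K$. The same follows for the union of the $C_K$. The cone of its map to $\Z$ lies in $D_{\ge c}$, and the lemma follows.
\end{proof}

\begin{lem}\label{L-fp}
Let $r\ge3$, and let $E'$ be the pullback of $E_r\to\IO_r$ along an epimorphism from a finitely presented group $O$. Then the kernel of $E'\to\Z^r$ is finitely presentable.
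\end{lem}
\begin{proof}
Let $\chi\ne0$ be a character of $\Z^r$. Choose a basis $x_1,\dots,x_r$ of $F_r$ with all $\chi(x_j)\ne0$, and put $p_j=(x_j,1)$ and $q_j=(1,x_j)$ in $F_r\times F_r$. For an index $i$ and a set $T\not\ni i$ of indices, let $\alpha$ conjugate the $x_j$ with $j\in T$ by $x_i$ and fix the others. Let $w_{i,T}=(\alpha,\beta)$, where $\alpha\beta^{-1}$ is conjugation by $x_i$. Then $\chi(w_{i,T})\ne0$. Any lift of $w_{i,T}$ to $E'$ commutes with $p_j$ for $j\notin T$ and with $q_j$ for $j\in T\cup\{i\}$.

These relations and $[p_j,q_l]=1$ define a right-angled Artin group through which $F_r\times F_r\to E'$ factors. Its flag complex is the complete bipartite graph on the $p_j$ and $q_l$, with cones attached along connected subgraphs. A square $p_jq_lp_{j'}q_{l'}$ lies in one of these subgraphs unless $\{j,j'\}=\{l,l'\}$. In that case a third index splits it into two squares which do. So the flag complex is simply connected, and $F_r\times F_r$ is $\chi$-good in $E'$ by (S5).

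Also $\chi\in\Sigma^1(F_r\times F_r)$. Lemma \ref{L-good}, applied to the Cayley complex of $O$, gives $\chi\in\Sigma^2(E')$. Now use (S1).
\end{proof}

\subsection{The action on $Y$}

Let $G\subset\Gamma$ be the preimage of the group generated by a transvection $v\mapsto v+f(v)a$, where $f$ and $a$ are primitive and $f(a)=0$. In the surface case $a$ is dual to $\pm f$. Thus $G=\bar N_n\rtimes\langle u\rangle$ for any lift $u$, and $G$ acts on $Y$.

A $p$-simplex $\sigma$ of $Y$ cuts $M_{n,0}$ into a cycle of $p+1$ \emph{pieces} $\pi\cong M_{r(\pi),2}$. Their ranks are positive and have sum $n-1$. The pieces give a direct decomposition of $\ker f$ in the free case, and of $\ker f/\langle a\rangle$ in the surface case. As $G$ acts trivially on this lattice, it acts on $Y$ without rotations.

In the surface case, the Dehn twist about a curve of $\sigma$ is central in the stabilizer $G_\sigma$ and maps to a generator of $G/\bar N_n$. In the free case write $a=\sum a_\pi$ with $a_\pi\in H_1(\pi)$, and put $G(\pi)=G_{r(\pi),a_\pi}$. The pointwise stabilizer of the cooriented system $\sigma$ in $\mathrm{Out}\,F_n$ is the product of the mapping class groups of the pieces. So $G_\sigma$ is the fiber product of the $G(\pi)$ over $\Z$. In both cases $G_\sigma$ maps onto $\Z$. Hence induction from $G_\sigma$ to $G$ preserves elementary modules and tame complexes.

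\begin{pro}\label{P-tame}
For this group $G$, there is a tame complex $C$ with a map $C\to\Z$ whose cone lies in $D_{\ge k+1}$.
\end{pro}
\begin{proof}
By Theorem \ref{T-Y}, the cone of $C_*(Y)\to\Z$ lies in $D_{\ge k+1}$. In the surface case $G_\sigma=(G_\sigma\cap\bar N_n)\times\Z$. A free resolution over the first factor shows that the trivial $G_\sigma$-module is tame. So $C=C_*(Y)$ works. In the free case we modify $C_*(Y)$ in two steps.

\medskip\noindent
\textbf{Step 1.} We construct, equivariantly and by induction on $r(\pi)$, nonnegatively graded complexes $\cE(\pi)\to\Z$ of free abelian groups. Each will represent $t\Z\to\Z$ over the ring $\Lambda_\pi$ of $G(\pi)$, and will have the form
\[ \cE(\pi)=\bigoplus_{\pi=\pi_1\cdots\pi_m}V(\pi_1)\otimes\cdots\otimes V(\pi_m). \]
The sum is over all subdivisions of $\pi$ into $m\ge1$ consecutive pieces, $V(\pi)$ is a free graded $\Lambda_\pi$-module, and concatenation is a map of augmented complexes.

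The terms with $m\ge2$ are already defined and form an augmented complex $\cD(\pi)$. The stabilizer of $\pi$ acts on it through $G(\pi)$, where only nonnegative powers of $u$ are used. Filter $\cD(\pi)$ by $m$. The graded parts are induced from tensor products of the complexes $V(\pi_i)=\cE(\pi_i)/\cD(\pi_i)$, which are tame by induction. A tensor product of elementary modules is elementary over the fiber product. So $\cD(\pi)$ is tame, and its augmentation lifts to $t\Z$. Choose a nonnegatively graded model of $t\Z$ in which the lift is a chain map, and attach free $\Lambda_\pi$-cells to $\cD(\pi)$ to make it a quasi-isomorphism. This defines $V(\pi)$ and $\cE(\pi)$ for one piece in each orbit. We extend to the orbit by inducing.

Now put
\[ C=\bigoplus_\sigma\Bigl(\bigotimes_{\pi\text{ a piece of }\sigma}\cE(\pi)\Bigr)[\dim\sigma]. \]
This is the chain complex of $Y$ with coefficients in these tensor products, the face maps being concatenation with the usual signs. Filtering by $\dim\sigma$ shows that $C$ is tame.

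\medskip\noindent
\textbf{Step 2.} We show that the cone of $C\to C_*(Y)$ lies in $D_{\ge k+1}$.

Filter each $\cE(\pi)$ by its truncations $\tau_{\ge j}$. This is compatible with concatenation. The quotient $\mathrm{gr}^j\cE(\pi)$ is a complex of free abelian groups whose only homology is $H_j(\cE(\pi))$. By Lemma \ref{L-piece}, this is $\Z$ for $j=0$, and zero for $0<j<c(r(\pi))-1$. In the induced filtration of $C$, the quotient of weight zero is quasi-isomorphic to $C_*(Y)$. So it suffices to see that the graded parts of positive weight lie in $D_{\ge k}$.

In such a part, call a piece \emph{marked} if its factor has $j>0$. Filter again by the total rank of the marked pieces minus their number. A face map which involves a marked piece increases this quantity. So the new graded complex splits according to the marked pieces $\pi_1,\dots,\pi_m$ and their weights $j_1,\dots,j_m$. Let $\rho_1,\dots,\rho_g$ be the ranks of the nonempty gaps between them. The summand is quasi-isomorphic to
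\[ \Bigl(\bigotimes_{i=1}^m\mathrm{gr}^{j_i}\cE(\pi_i)\otimes\bigotimes_{l=1}^g\widetilde C_*(\cL(\rho_l))[1]\Bigr)[m+g-1]. \]
By Lemma \ref{L-one}, its homology lies in degrees at least
\[ \sum_ic(r(\pi_i))+\sum_l\bigl(d(\cL(\rho_l))+1\bigr)-1\ \ge\ \frac{n-1}2-1\ >\ k-1. \]
Both filtrations are finite in each degree, so the proposition follows.
\end{proof}

Call a group with an epimorphism to $\Z$ \emph{fibered} if the kernel is finitely presentable.

\begin{pro}\label{P-fib}
If $n\ge6$, every homomorphism from a finitely presented group to $G$ factors through a fibered group, compatibly with the maps to $\Z$.
\end{pro}
\begin{proof}
Each vertex stabilizer $G_v$ is a filtered colimit of fibered groups. This follows from Lemma \ref{L-fp} in the free case, and from the direct product decomposition in the surface case. Each edge stabilizer is a directed union of subgroups which map onto $\Z$ with finitely generated kernel. In the free case it is itself such a group, since the $J_r$ are finitely generated.

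By Theorem \ref{T-Y}, $Y$ is simply connected. So the given homomorphism factors through the fundamental group $G'$ of a subcomplex of groups over a finite connected $\Delta\subset Y^{(2)}/G$. We may take the vertex groups to be the $G_v$, the edge groups to be as just described, and the face groups to map isomorphically onto $\Z$.

Let $\Phi$ be the fundamental group of the graph of groups on $\Delta^{(1)}$ with vertex groups $G_v$ and with edge groups cyclic subgroups of the chosen ones, mapping onto $\Z$. The kernel $\Phi^0$ of $\Phi\to\Z$ is the free product of the groups $G_v\cap\bar N_n$ and a free group of finite rank. The kernel of $G'\to\Z$ is the fundamental group of a complex of groups over $\Delta$ with finitely generated edge groups. So the kernel of $\Phi\to G'$ is the normal closure \emph{in $\Phi^0$} of a finite set $A$.

Fix $u\in\Phi$ mapping to $1\in\Z$. Finitely many identities express that $u^{\pm1}Au^{\mp1}$ lies in this normal closure. Replace the $G_v$ by fibered groups, far enough along their systems that the edge generators, $u$, $A$ and these identities lift. Dividing the resulting group by $A$ gives a fibered group. The filtered colimit of these quotients is $G'$, so the homomorphism factors through one of them.
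\end{proof}

\section{Finiteness properties of $\IA_n$ and the Torelli group}\label{S-N}

\subsection{Local actions}

Let $\Omega$ be a compact, totally disconnected Hausdorff space, and $\omega\in\Omega$. A \emph{local action} of $Q$ consists of continuous self-maps $B\mapsto B\cdot q$ of $\Omega$ fixing $\omega$, such that $B\cdot1=B$ and $(B\cdot q)\cdot q'=B\cdot(qq')$ near $\omega$. The neighborhood may depend on $q$ and $q'$. Words act letter by letter.

Let $U\subset Q$ be a subgroup with a finite symmetric generating set. A subset of $\Omega$ is \emph{$U$-invariant} if the generators map it into itself. For subsets close enough to $\omega$ this does not depend on the generators, and if $U$ is finitely presented then $U$ acts on such a subset in the ordinary sense. We call $U$ \emph{stable} if $\omega$ has arbitrarily small invariant neighborhoods. Stability passes to finitely generated subgroups. The local action is \emph{expansive} if some neighborhood of $\omega$ contains no nonempty $Q$-invariant set other than $\{\omega\}$.

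\begin{lem}\label{L-nil}
If $U$ and $\langle v\rangle$ are stable and $v$ normalizes $U$, then $U\langle v\rangle$ is stable.
\end{lem}
\begin{proof}
Take a small $U$-invariant neighborhood $\mathcal V$ on which the relations $v^{\pm1}v^{\mp1}=1$ and $sv^{\pm1}=v^{\pm1}w_s^\pm$ hold. Here $s$ runs over the generators of $U$, and the $w_s^\pm$ are words in them. Then $\{B\mid B\cdot v^j\in\mathcal V\text{ for all }j\in\Z\}$ is a neighborhood of $\omega$ in $\mathcal V$, invariant under $v^{\pm1}$. It is $U$-invariant because, by induction on $|j|$, its points satisfy $B\cdot sv^j=B\cdot v^jw$ for a word $w$ in the generators of $U$.
\end{proof}

\begin{pro}\label{P-iso}
Let $n\ge4$. If a local action of $Q$ is expansive and each transvection generates a stable subgroup, then $\omega$ is isolated.
\end{pro}
\begin{proof}
We use two theorems. Every element of $Q$ is a product of a bounded number of powers of the root elements $x_\alpha$ (Carter--Keller \cite{CK}, Tavgen \cite{Ta}). For every commutative ring, the kernel $K_2$ of the map from the Steinberg group of this root system to the matrix group is central (van der Kallen \cite{vdK}, Lavrenov \cite{La}).

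Each $\langle x_\alpha\rangle$ is stable. For a short symplectic root this follows from Lemma \ref{L-nil}, since $x_\alpha$ lies in a group generated by three commuting transvections. By the same lemma, for $\alpha\ne-\beta$ the nilpotent group generated by the $x_{i\alpha+j\beta}$ with $i,j\ge0$ is stable.

Let $\mathcal S$ be the set of letters $x_\alpha^{\pm1}$, and put $I=Q\times\mathcal S$. Call a family $(w_i)_{i\in I}$ of words \emph{bounded} if each $w_i$ is a product of a bounded number of powers of letters. By stability, a bounded family is equicontinuous at $\omega$. Identify two bounded families if there is one neighborhood of $\omega$ on which $w_i$ and $w_i'$ agree for all $i$. By equicontinuity, the classes form a group under concatenation. The families $(x_\alpha^{a_i})$ with $(a_i)\in\Z^I$ satisfy the Steinberg relations, since each of the nilpotent groups above acts on a neighborhood of $\omega$. So our group is a quotient of the Steinberg group over the ring $\Z^I$. A bounded family of words which are trivial in $Q$ comes from $K_2$, and is therefore central.

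Choose words $w(q)$ representing the $q\in Q$, each a product of a bounded number of powers of letters, with $w(1)$ empty. For $i=(q,s)$ put $c_i=w(q)\,s\,w(qs)^{-1}$. Let $\mathcal U$ be a neighborhood witnessing expansiveness. There is a compact open neighborhood $\mathcal W$ of $\omega$ such that, for all $B\in\mathcal W$, $i=(q,s)\in I$ and $s'\in\mathcal S$,
\[ B\cdot w(q)\in\mathcal U,\qquad B\cdot c_iw(qs)=B\cdot w(q)s,\qquad B\cdot c_is'=B\cdot s'c_i. \]
If $B\in\mathcal W$ is fixed by all $c_i$, then $\{B\cdot w(q)\mid q\in Q\}$ is an invariant subset of $\mathcal U$, and so $B=\omega$.

The set of $B\in\mathcal W$ with $B\cdot s\notin\mathcal W$ for some $s\in\mathcal S$ is compact and misses $\omega$. Each of its points is moved by some $c_i$, which is an open condition. So there is a finite $I_0\subset I$ such that each of its points is moved by some $c_i$ with $i\in I_0$. Put
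\[ \mathcal V=\{B\in\mathcal W\mid B\cdot c_i=B\text{ for all }i\in I_0\}. \]
This is a neighborhood of $\omega$, since $I_0$ is finite. For $B\in\mathcal V$ and $s\in\mathcal S$ we have $B\cdot s\in\mathcal W$, and $B\cdot sc_i=B\cdot c_is=B\cdot s$ for $i\in I_0$. So $\mathcal V$ is invariant, and $\mathcal V=\{\omega\}$.
\end{proof}

\subsection{The space of relations}

\begin{thm}\label{T-N}
If $n\ge2k+2$, then $N_n$ and $\bar N_n$ are of type $F_k$.
\end{thm}
\begin{proof}
We use induction on $n$, so that \eqref{eq-ind} holds, and then on $k\ge1$. Write $N=\bar N_n$. It suffices to prove the following two implications.
\begin{itemize}
\item[(a)] If $N$ is of type $FP_{k-1}$, then it is of type $FP_k$.
\item[(b)] If $n\ge6$ and $N$ is of type $FP_2$, then it is finitely presentable.
\end{itemize}
In (a), let $P_{k-1}\to\cdots\to P_0\to P_{-1}=\Z$ be a partial resolution by finitely generated free $\Z[N]$-modules. Put $\cR=\ker(P_{k-1}\to P_{k-2})$, and let $\Omega$ be the set of submodules of $\cR$. In (b), write $N=F/\cR$ with $F$ free of finite rank, and let $\Omega$ be the set of normal subgroups of $F$ contained in $\cR$. In (b), generation always means normal generation in $F$.

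The set $\Omega$ is closed in $2^{\cR}$. The sets $\{B\mid B\supset A\}$, with $A\subset\cR$ finite, form a basis of neighborhoods of $\omega=\cR$. So $\cR$ is finitely generated if and only if $\omega$ is isolated. We verify the hypotheses of Proposition \ref{P-iso}.

For $\gamma\in\Gamma$, lift conjugation by $\gamma$ to a semilinear chain map $\phi_\gamma$ of $P$ in (a), and to an endomorphism $\phi_\gamma$ of $F$ in (b). For $\gamma\in N$ take multiplication by $\gamma$, respectively an inner automorphism; these preserve every $B\in\Omega$. Two lifts of the same conjugation agree on $\cR$ modulo a finitely generated member of $\Omega$. In (a) they differ there by $\partial h$, where $h$ is a chain homotopy from $P_{k-1}$ to the next term of a resolution. In (b) compare them on a basis; they then agree on all of $F$ modulo this member. Hence $B\cdot q=\phi_\gamma^{-1}(B)\cap\cR$, for a chosen lift $\gamma$ of $q$, defines a local action of $Q$.

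\medskip\noindent
\textbf{Expansiveness.} Fix a finite monoid presentation of $\Gamma$ whose generators include generators of $N$, which in (b) are the basis of $F$ and its inverses. It suffices to find a finite $A\subset\cR$ whose images under all composites of the corresponding maps $\phi$ generate $\cR$. Start with a finite set modulo which these maps satisfy the defining relations. Let $B_0\in\Omega$ be generated by all its images.

In (b), $\Gamma$ now acts on $F/B_0$, and the basis elements act by conjugation. So $\cR/B_0$ is central. It is thus a quotient of $\cR/[F,\cR]$, which is finitely generated since $N$ is of type $FP_2$. Adding generators gives $A$.

In (a), $M=\cR/B_0$ is a $\Gamma$-module, and we must show that it is finitely generated over $\Gamma$. The projection $\cR\to M$ defines a $Q$-invariant class $\zeta\in H^k(N;M)$. Let $M_\lambda$ run over the quotients of $M$ by finitely generated $\Gamma$-submodules, so that $\varinjlim M_\lambda=0$. For a group of type $FP_j$, a direct system of coefficients with limit zero has cohomology with limit zero in degrees $\le j$. Hence
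\[ \varinjlim H^p(Q;H^j(N;M_\lambda))=0\quad(j<k),\qquad\varinjlim H^k(\Gamma;M_\lambda)=0. \]
The Hochschild--Serre spectral sequence gives $\varinjlim H^k(N;M_\lambda)^Q=0$. So $\zeta$ dies for some $\lambda$. This means that the surjection $\cR\to M_\lambda$ extends to $P_{k-1}$. Therefore $M_\lambda$ is finitely generated, and so is $M$.

\medskip\noindent
\textbf{Stability.} Let $u\in\Gamma$ lift a transvection, put $\phi=\phi_u$, and let $A\subset\cR$ be finite. We claim that $\bigcup_{j\ge0}\phi^j(A)$ lies in a finitely generated member of $\Omega$. The claim for $u$ and for $u^{-1}$ shows that the points whose whole orbit stays in a given small neighborhood form an invariant neighborhood of $\omega$, as required.

In (a), let $u$ act on $P$ by $\phi$. Attach a free $\Lambda$-cell of degree $k$ along each element of $A$, to get a complex $T$. It is free over $\Z[N]$. By \eqref{eq-res} it is equivalent over $\Lambda$ to a finite free complex of dimension $\le k$. So $T\to\Z$ lifts to the complex of Proposition \ref{P-tame}, and hence factors through a complex which is perfect over $\Z[N]$. Extend $P$ to a resolution $P'$. We obtain a $\Z[N]$-chain map $\psi:T\to P'$ over the identity of $\Z$, with image in a finitely generated subcomplex. On $P$ it is homotopic to the inclusion, by a homotopy $h$. An element $z\in\phi^j(A)$ is a boundary $\partial y$ in $T$, so
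\[ z=\partial\psi(y)+\partial h(z)\in\partial\psi(T_k)+\partial h(P_{k-1}). \]
This proves the claim.

In (b), consider the finitely presented group
\[ \langle F,u\mid A,\ uxu^{-1}=\phi(x)\text{ for }x\text{ in the basis}\rangle. \]
Its map to $N\langle u\rangle$ factors through a fibered group by Proposition \ref{P-fib}. So $F\to N$ factors through a finitely presented group $N'$ in which all $\phi^j(A)$ die. The map $N'\to N$ lifts to $F/B$ for some finitely generated $B\in\Omega$. After enlarging $B$, the composite $F\to N'\to F/B$ is the projection. Then $B$ contains all $\phi^j(A)$.

By Proposition \ref{P-iso}, $\omega$ is isolated in both cases.
\end{proof}

\section{Subgroups containing a term of the lower central series}\label{S-J}

Let $k\ge1$ and $n\ge3k+2$. By Theorem \ref{T-N}, $N_n$ is of type $F_k$.

\subsection{The commutator subgroup}

A \emph{block} is a conjugate of the standard subgroup $N_2\subset N_n$ under $\Aut F_n$, respectively under the mapping class group of $M_{n,1}$. The blocks generate $N_n$ \cite{Mag,J1}. Call a character of $N_n$ \emph{generic} if it is nonzero on every block.

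\begin{lem}\label{L-gen}
Every generic character $\chi$ lies in $\Sigma^k(N_n)$.
\end{lem}
\begin{proof}
The group $N_r$ acts without rotations on $W(M_{r,1})$, and the stabilizer of a $p$-simplex is a copy of $N_{r-p-1}$. We consider the copies of $N_r$ in $N_n$ obtained by iterating this. Each copy of $N_{r-2}$ in $N_r$ commutes with a block, supported on the two handles which were removed.

We show by induction on $i$ that $H_i(N_r;\Nov_\chi)=0$ for $r\ge3i+2$. If $r\ge3i+1$, then $i<r/2$, and $r-p-1\ge3(i-p)+2$ for $p\ge1$. As in Lemma \ref{L-van}, $H_i(N_r;\Nov_\chi)$ is then generated by classes from copies of $N_{r-1}$. For $r\ge3i+2$ we can apply this twice, so it is generated by classes from copies of $N_{r-2}$. These classes vanish, since such a copy commutes with an element of $N_r$ on which $\chi$ is nonzero.

By (S1), it remains to show that $\chi\in\Sigma^2(N_n)$ when $n\ge8$. By Theorem \ref{T-N}, the groups $N_{n-2}$, $N_{n-1}$ and $N_n$ are finitely presentable. Each copy of $N_{n-2}$ is $\chi$-good in $N_n$, because its inclusion factors through $N_{n-2}\times\Z$ with $\chi$ nonzero on $\Z$. For $r\ge5$, the complex $W(M_{r,1})$ is simply connected, and $\chi\in\Sigma^1(N_r)$ by the preceding argument applied to $N_r$. So Lemma \ref{L-good} shows first that each copy of $N_{n-1}$ is $\chi$-good, and then that $N_n$ is.
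\end{proof}

\begin{pro}\label{P-com}
The set $\Sigma^k(N_n)$ is the whole character sphere. In particular $\gamma_2N_n$ is of type $F_k$.
\end{pro}
\begin{proof}
The group $H_1(N_n;\mathbf R)$ is $H^*\otimes\bigwedge^2H\otimes\mathbf R$ in the free case \cite{Ka}, and $\bigwedge^3\mathbf R^{2n}$ in the surface case \cite{J2}. So $Q$ acts on the characters through an algebraic representation of a connected group in which it is Zariski dense. Hence every orbit is irreducible in the Zariski topology.

Suppose that the complement of $\Sigma^k(N_n)$ is nonempty. It is compact and invariant, so it contains a minimal nonempty closed invariant set $X$. By Lemma \ref{L-gen}, $X$ is covered by the annihilators of the countably many blocks. By Baire's theorem, one of them has interior in $X$. By minimality and compactness, finitely many of them cover $X$. So the orbit of some $\chi\ne0$ lies in a finite union of annihilators, and by irreducibility in one of them. Then $\chi$ vanishes on all blocks, a contradiction. The last assertion follows from (S1).
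\end{proof}

\subsection{The deeper terms}

\begin{lem}\label{L-dis}
Let $N$ be finitely generated, and let $K\subset K_1\subset\gamma_2N$ be normal subgroups of $N$. Suppose that $N/K$ is nilpotent and that $K_1/K$ is cyclic and central in it. If $K_1$ is of type $F_k$, then so is $K$.
\end{lem}
\begin{proof}
We may assume that $K_1/K$ is infinite. Let $\chi:K_1\to\Z$ be either epimorphism with kernel $K$. It is invariant under conjugation by $N$. Take $X$ and $h$ for $(K_1,\chi)$ as in (S2). For each $s$ in a finite symmetric generating set of $N$, choose a cellular map $f_s:X\to X$ with $f_s(gx)=sgs^{-1}f_s(x)$ for $g\in K_1$. The function $h\circ f_s-h$ is $K_1$-invariant. So on the $k$-skeleton its absolute value is bounded by a constant $C$.

A cyclic subgroup of the commutator subgroup of a finitely generated nilpotent group is distorted: the $m$-th power of a generator has word length $o(|m|)$. Hence there is $g=s_1\cdots s_l\in K_1$ with $\chi(g)<-Cl$. The map $g^{-1}f_{s_1}\cdots f_{s_l}$ is $K_1$-equivariant, and it raises $h$ on the $k$-skeleton by at least $-\chi(g)-Cl>0$. By (S2), $\chi\in\Sigma^k(K_1)$. This holds for both choices of $\chi$, so (S1) applies.
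\end{proof}

\begin{thm}\label{T-main}
Let $n\ge3k+2$, and let $N$ be $N_n$ or $\bar N_n$. Every subgroup $K\subset N$ containing some $\gamma_cN$ is of type $F_k$.
\end{thm}
\begin{proof}
By taking preimages we may assume that $N=N_n$, and we may take $c\ge2$. The group $N/\gamma_cN$ is finitely generated and nilpotent. So $\gamma_2N$ is joined to $\gamma_cN$ by a finite chain of normal subgroups of $N$ with cyclic central quotients. By Proposition \ref{P-com} and Lemma \ref{L-dis}, $\gamma_cN$ is of type $F_k$. The quotient $K/\gamma_cN$ is finitely generated and nilpotent, hence of type $F_\infty$. Therefore $K$ is of type $F_k$.
\end{proof}

\end{document}
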